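\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=3cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\newtheorem{coralph}[thmalph]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\jac}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Power-saving bounds for correlations of Kloosterman fractions and Jacobi symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a power saving for correlations of every order between Kloosterman fractions, or Jacobi symbols, at shifted lattice points $(m+a_i,n+b_i)$, and more generally at affine images of $(m,n)$. This is the analogue of Chowla's conjecture for these functions of two variables. The result is unconditional, although for fixed $n$ the length of the sum over $m$ may be an arbitrarily small power of its modulus. It follows that modular inverses to neighbouring moduli are jointly equidistributed, and that the square-root bound conjectured by Duke, Friedlander and Iwaniec for bilinear forms with Kloosterman fractions holds in almost all small boxes.
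\end{abstract}

\section*{Introduction}

The inverse $\overline m$ of $m$ modulo $n$ and the Jacobi symbol $\jac mn$ are expected to behave randomly, apart from their reciprocity laws. As in Chowla's conjecture for the M\"obius function, a natural test is whether their values at finitely many nearby points are independent. With $e(x)=e^{2\pi ix}$, this asks for cancellation in the sums
\begin{equation}\label{eq:intro}
 \sum_{m,n\leq N}\ \prod_{i=1}^k e\Big(h_i\frac{\overline{m+a_i}}{n+b_i}\Big)
 \qquad\text{and}\qquad
 \sum_{m,n\leq N}\ \prod_{i=1}^k\jac{m+a_i}{n+b_i},
\end{equation}
where the points $(a_i,b_i)$ are distinct and undefined terms are omitted.

If all $b_i$ are equal, Weil's bound gives a power saving. If the $b_i$ take $j$ different values, the sum over $m$ has length $N$ and modulus about $N^j$. Completing it gains nothing already for $j=2$, and for general moduli the cancellation in such short sums is a long-standing open problem. We are not aware of an earlier power saving in the first sum even for the three points $(0,0)$, $(1,0)$, $(0,1)$.

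In this paper we obtain a power saving for all $k$. We use the fact that both functions transform in a simple way under $\mathrm{SL}(2,\Z)$. Hence the sum may be taken along lines of any rational slope, and the slope can be chosen so that all moduli have a convenient factor.

\subsection*{Statement of the results}

By a \emph{type} we mean a triple $\tau=(g,h,\kappa)\in\Z\times\Z\times\{0,1\}$. It is \emph{non-trivial} if $(h,\kappa)\neq(0,0)$. Put
$$ K_\tau(m,n)=\jac mn^{\kappa}e\Big(\frac{gm+h\overline m}{n}\Big) $$
if $n\geq1$, $\gcd(m,n)=1$ and, in the case $\kappa=1$, $n$ is odd. At all other points of $\Z^2$ put $K_\tau(m,n)=0$.

For $1\leq i\leq k$ let $\tau_i=(g_i,h_i,\kappa_i)$ be a type, and let $\psi_i(v)=A_iv+u_i$, where $A_i$ is a non-singular integral $2\times2$ matrix and $u_i\in\Z^2$. We call the zero $z_i\in\Q^2$ of $\psi_i$ its \emph{centre}, and write
$$ \mathcal K(v)=\prod_{i=1}^kK_{\tau_i}(\psi_i(v)). $$
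The sums \eqref{eq:intro} arise when every $A_i$ is the identity. Our main result is the following.

\begin{thmalph}\label{thm:main}
Let $k,B,R,N$ be positive integers. Assume that the entries of the $A_i$ are at most $R$ and those of the $u_i$ at most $RN$ in absolute value, and that $|g_i|,|h_i|\leq N^B$. Assume further that $\tau_1$ is non-trivial and that $z_i\neq z_1$ for $2\leq i\leq k$. Then for every convex set $\Omega\subseteq[-N,N]^2$ and every real polynomial $\phi$ of degree at most $B$ we have
$$ \sum_{v\in\Omega\cap\Z^2}\mathcal K(v)\,e(\phi(v))\ll_{k,B,R}N^{2-\delta},\qquad \delta=\delta(k,B)=\frac1{k\,2^{k+2B+5}}. $$
\end{thmalph}

The condition on the centres cannot be dropped, since $\overline m/n+\overline n/m\equiv1/(mn)$ modulo $1$. We record three consequences. Here $s(m,n)$ denotes the Dedekind sum.

\begin{coralph}\label{cor:main}
\begin{enumerate}[(1)]
\item Fix $\psi_1,\ldots,\psi_k$ with pairwise distinct centres and write $\psi_i(v)=(m_i,n_i)$. Let $V_N$ be the set of $v\in\{1,\ldots,N\}^2$ with $n_i\geq1$ and $\gcd(m_i,n_i)=1$ for all $i$. There is $\eta=\eta(k)>0$ such that, uniformly in intervals $I_i\subseteq\R/\Z$,
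$$ \#\Big\{v\in V_N:\frac{\overline{m_i}}{n_i}\in I_i\text{ for all }i\Big\}=|I_1|\cdots|I_k|\cdot\#V_N+O(N^{2-\eta}). $$
The same holds with $12\,s(m_i,n_i)$ in place of $\overline{m_i}/n_i$. Among the $v\in V_N$ with all $n_i$ odd, the $2^k$ sign patterns of the symbols $\jac{m_i}{n_i}$ occur equally often up to $O(N^{2-\eta})$.
\item Under the assumptions of Theorem~\ref{thm:main} there is $\eta=\eta(k,B)>0$ such that
$$ \sum_{1\leq m,n\leq N}\alpha_m\beta_n\,\mathcal K(m,n)\ll_{k,B,R}N^{2-\eta} $$
for all complex numbers with $|\alpha_m|,|\beta_n|\leq1$.
\item For all $\varepsilon,C>0$ and every positive integer $B$ there is $\eta>0$ with the following property. Let $1\leq H\leq N^\eta$ and $1\leq|h|\leq N^B$ be integers. Then for all but $O_{\varepsilon,B,C}(N^2H^{-C})$ pairs $(x,y)\in\{1,\ldots,N\}^2$ the inequality
$$ \Bigg|\sum_{x<m\leq x+H}\ \sum_{\substack{y<n\leq y+H\\ \gcd(m,n)=1}}\alpha_m\beta_n\,e\Big(h\frac{\overline m}{n}\Big)\Bigg|\leq H^{\frac12+\varepsilon}\|\alpha\|_2\|\beta\|_2 $$
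holds simultaneously for all complex sequences $\alpha$ and $\beta$.
\end{enumerate}
\end{coralph}

By (2), the power saving in \eqref{eq:intro} persists when $m$ and $n$ run over primes. The exponent $\frac12$ in (3) is best possible, as one sees by taking $\alpha$ supported at one point. On the other hand, $\delta$ is very small. One expects the sums \eqref{eq:intro} to be much smaller than our bound, and our method does not come close to showing this.

\subsection*{Relation to previous work}

We have not found correlations with several moduli, as in \eqref{eq:intro}, treated in print. The closest results known to us are these:
\begin{itemize}
\item For a single modulus, correlations are controlled by Weil's bound \cite{We48}; see Cobeli--Gonek--Zaharescu \cite{CGZ03} for patterns of inverses modulo a prime. Vardi \cite{Va87} proved that every positive multiple of a single Dedekind sum is equidistributed modulo $1$. Corollary~\ref{cor:main}~(1) concerns only the multiple $12$, but any number of points.
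\item Burgess \cite{Bu63} bounded character sums of length $q^{1/4+\varepsilon}$ to cube-free moduli $q$, which in the second sum in \eqref{eq:intro} reaches three different moduli. To treat any number of moduli for each $n$ separately one would need unproved hypotheses on short sums, such as Hooley's Hypothesis $R^*$ \cite{Ho78} or Conjecture $C_n$ of Friedlander--Iwaniec--Mazur--Rubin \cite{FIMR13}.
\item Heath-Brown \cite{HB78,HB01} and Graham--Ringrose \cite{GR90} bounded very short sums to moduli that factor well. Applied to \eqref{eq:intro} for fixed $n$, their method fails when the numbers $n+b_i$ are prime or nearly prime. Discarding such $n$ leads to logarithmic savings at best.
\item Duke--Friedlander--Iwaniec \cite{DFI97} proved the first power saving for bilinear forms with a single Kloosterman fraction in the balanced range. They conjectured that the matrix $(e(h\overline m/n))_{m,n\leq N}$ has norm $O(N^{1/2+\varepsilon})$. After work of Bettin--Chandee \cite{BC18}, the best bound is $O(N^{11/12+\varepsilon})$, due to Pascadi \cite{Pa26}. Corollary~\ref{cor:main}~(2) extends the power saving to products of fractions, with a much weaker exponent, and (3) is a local form of the conjecture. The conjecture itself remains open.
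\item El Abdalaoui--Shparlinski--Steiner \cite{ESS22} formulated a Chowla conjecture for complete Kloosterman sums to consecutive moduli. That is a problem in one variable, and our results do not apply to it.
\end{itemize}

\subsection*{Method of proof}

Restricted to a line of rational slope, $K_\tau$ is a smooth phase times a periodic function. Its modulus is a determinant $c$ which is constant along the line (see Section~\ref{sec:lines}). For quadratic symbols, such a passage to lines is used in \cite{FIMR13}. Thus $\mathcal K$ has $k$ moduli on each line, and they change with the slope. If each of them has a prime factor of size about $N^{1/(5k)}$, the $q$-analogue of van der Corput's method \cite{HB78,GR90} removes the $k$ large cofactors, and Weil's bound modulo one of the primes gives a saving.

For a given slope only some of the lines are of this kind. But the conditions for two different slopes are independent, so an average over $N^{1/(30k)}$ slopes covers the lattice almost evenly by good lines (see Section~\ref{sec:slopes}). This step produces the power saving. It is a variance computation in the manner of Tur\'an, and it plays the role that Jutila's variant of the circle method \cite{Ju97}, with factorable moduli, plays in the work of Munshi \cite{Mu13}.

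\subsection*{Structure of the paper}

Section~\ref{sec:lines} describes $K_\tau$ on a line. Section~\ref{sec:short} contains the differencing inequality and the bound for complete sums. In Section~\ref{sec:slopes} we construct weights which select the good lines. These ingredients are combined in Section~\ref{sec:estimate}. The standard facts that we quote are stated in the Appendix.

\section{Kloosterman fractions on lattice lines}\label{sec:lines}

For an odd prime $p$, $\lambda\in\F_p$ and $\kappa\in\{0,1\}$ we put
$$ T_{p,\lambda,\kappa}(n)=\jac np^{\kappa}e\Big(\frac{\lambda\overline n}{p}\Big)\quad\text{if }p\nmid n,\qquad T_{p,\lambda,\kappa}(n)=0\quad\text{if }p\mid n. $$
Consider a line $m(x)=m(0)+\mu x$, $n(x)=n(0)+\nu x$ with integer coefficients and $\nu\neq0$. The integer
$$ c=\nu\,m(x)-\mu\,n(x) $$
does not depend on $x$.

\begin{prop}\label{prop:line}
Let $\tau=(g,h,\kappa)$ be a type, and suppose that $c=pq$ with a prime $p\nmid2q\nu$. Put $Y=gc/\nu+h\nu/c$ and $\lambda=-h\nu\overline q\in\F_p$. Then there is a function $G:\Z\to\C$ of period $8|q\nu|$, with $|G|\leq1$, such that
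\begin{equation}\label{eq:factor}
 K_\tau(m(x),n(x))=G(x)\,T_{p,\lambda,\kappa}(n(x))\,e\Big(\frac Y{n(x)}\Big)\qquad\text{whenever }n(x)\geq1.
\end{equation}
\end{prop}

The proof takes up the rest of this section. We abbreviate $m=m(x)$ and $n=n(x)$.

\subsection{The support}

If $p\mid n$, then $p\mid\nu m$, so $p\mid m$ and both sides of \eqref{eq:factor} vanish. On the set $\mathcal X$ of integers $x$ with $n\geq1$ and $p\nmid n$, equation \eqref{eq:factor} defines $G(x)$, and $|G(x)|\leq1$. It suffices to show that for $x\in\mathcal X$ this value depends only on $x$ modulo $8q\nu$, because $G$ can then be extended periodically.

For $x\in\mathcal X$ the number $\gcd(m,n)$ divides $c$ and is prime to $p$. Hence it equals $\gcd(m,n,q)$ and depends only on $x$ modulo $q$. The parity of $n$ depends only on $x$ modulo $2$. So the class of $x$ modulo $2q$ decides whether $G(x)=0$. From now on we consider only those $x\in\mathcal X$ with $G(x)\neq0$.

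\subsection{The fraction}

Choose integers $y,z$ with $my-nz=1$ and put $t=\nu z-\mu y$. Then
\begin{equation}\label{eq:t}
 tm=cz-\mu,\qquad tn=cy-\nu.
\end{equation}
In particular $t\equiv-\nu\overline n$ modulo $p$. Since $\gcd(m,n)=1$, the congruences $tm\equiv-\mu$ and $tn\equiv-\nu$ modulo $q$ have only one solution modulo $q$. Therefore $t$ modulo $q$ depends only on $x$ modulo $q$. By \eqref{eq:t} and the Chinese remainder theorem,
$$ \frac{\overline m}n\equiv\frac yn=\frac t{pq}+\frac\nu{cn}\equiv\frac{t\overline p}q-\frac{\nu\,\overline{qn}}p+\frac\nu{cn}\pmod 1. $$
Further, $m/n=\mu/\nu+c/(\nu n)$. Comparing with \eqref{eq:factor} we find
$$ G(x)=e\Big(\frac{g\mu}\nu+\frac{ht\overline p}q\Big)\left(\jac mn\jac np\right)^{\kappa}. $$
This proves the proposition for $\kappa=0$.

\subsection{The Jacobi symbol}

Let $\kappa=1$, so that $n$ is odd. It remains to show that $\jac mn\jac np$ depends only on $x$ modulo $8q\nu$. We use the Hilbert symbols $(\cdot,\cdot)_\ell$. Put $a=c\nu$, so that $a\equiv\nu^2m$ modulo $n$. For a prime $\ell\nmid2a$, formula \eqref{eq:hilbert1} gives $(a,n)_\ell=1$ if $\ell\nmid n$, and $(a,n)_\ell=\jac m\ell^{\ord_\ell n}$ if $\ell\mid n$. As $n>0$, the product formula \eqref{eq:hilbert2} yields
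$$ \jac mn=\prod_{\ell\mid2a}\chi_\ell,\qquad\text{where}\quad
 \chi_\ell=\begin{cases}(a,n)_\ell&\text{if }\ell\nmid n,\\(am,n)_\ell&\text{if }\ell\mid n.\end{cases} $$
We have $\chi_p=\jac np$ because $\ord_pa=1$, and $\chi_2$ depends only on $n$ modulo $8$.

Every other $\ell$ in the product is an odd prime dividing $q\nu$, and we claim that $\chi_\ell$ depends only on $x$ modulo $\ell$. With $j=\ord_\ell\nu$, this class determines $m$ modulo $\ell$ and $n$ modulo $\ell^{j+1}$. It therefore determines which of the following three cases occurs.
\begin{itemize}
\item If $\ell\nmid n$, it determines the square class of $n$ in $\Q_\ell^\times$, and hence $\chi_\ell$.
\item If $1\leq\ord_\ell n\leq j$, then $\ell\nmid m$, and it determines the square classes of both $m$ and $n$.
\item If $\ord_\ell n>j$, then $\ell\nmid m$ and $am=(\nu m)^2\big(1-\frac{\mu n}{\nu m}\big)$ is a square in $\Q_\ell^\times$, so $\chi_\ell=1$.
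\end{itemize}
This proves the claim and Proposition~\ref{prop:line}. \qed

\section{Short sums to factorable moduli}\label{sec:short}

For a function $F$ on $\Z$ we write $\Delta_yF(x)=F(x+y)\overline{F(x)}$. In this formula the bar denotes complex conjugation.

\subsection{Differencing}

The following is the $q$-van der Corput inequality of \cite{HB78,GR90}, in the form that we need.

\begin{lem}\label{lem:vdc}
Let $F,G_1,\ldots,G_J:\Z\to\C$ be bounded by $1$. Suppose that $F$ is supported in an interval containing at most $X$ integers, and that $G_j$ has period $d_j\geq1$. Let $H\geq2$ be an integer with $Hd_j\leq X$ for all $j$. Then
$$ \Big|\frac1X\sum_xG_1(x)\cdots G_J(x)F(x)\Big|^{2^J}\ll_J\frac1H+\max_{1\leq s_1,\ldots,s_J<H}\Big|\frac1X\sum_x\Delta_{s_1d_1}\cdots\Delta_{s_Jd_J}F(x)\Big|. $$
\end{lem}

\begin{proof}
Put $F_1=G_2\cdots G_JF$. By periodicity,
$$ H\sum_xG_1(x)F_1(x)=\sum_xG_1(x)\sum_{s=1}^HF_1(x+sd_1), $$
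and at most $2X$ values of $x$ contribute on the right. We bound $|G_1|$ by $1$, apply the Cauchy--Schwarz inequality and expand the square. This gives
$$ \Big|\frac1X\sum_xG_1(x)F_1(x)\Big|^2\leq\frac2H+2\max_{1\leq s<H}\Big|\frac1X\sum_x\Delta_{sd_1}F_1(x)\Big|. $$
The functions $\Delta_{sd_1}F$ and $\Delta_{sd_1}G_j$ ($j\geq2$) again satisfy the assumptions, so the lemma follows by induction on $J$.
\end{proof}

\subsection{Complete sums}

Differencing never destroys the oscillation of $T_{p,\lambda,\kappa}$, provided that no shift is divisible by $p$.

\begin{lem}\label{lem:complete}
Let $J\geq1$, let $p>2^J$ be prime and let $T=T_{p,\lambda,\kappa}$ with $(\lambda,\kappa)\neq(0,0)$. If $p\nmid y_1\cdots y_J$, then
$$ \sum_{n\in\F_p}\Delta_{y_1}\cdots\Delta_{y_J}T(n)\ll_J\sqrt p. $$
\end{lem}

\begin{proof}
Define integers $\gamma_t$ by
$$ \prod_{j=1}^J(Z^{y_j}-1)=\sum_{t\in\F_p}\gamma_tZ^t\qquad\text{in }\Z[Z]/(Z^p-1), $$
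so that $\sum_t|\gamma_t|\leq2^J$. For all but at most $2^J$ values of $n$, the summand in the lemma equals $\jac{f_1(n)}p^\kappa e(\lambda f_2(n)/p)$, where
$$ f_1(n)=\prod_{\gamma_t\text{ odd}}(n+t),\qquad f_2(n)=\sum_{\gamma_t\neq0}\frac{\gamma_t}{n+t}. $$
If $Z$ is replaced by a primitive $p$-th root of unity in an algebraic closure of $\F_2$, none of the factors $Z^{y_j}-1$ vanishes. Hence some $\gamma_t$ is odd. This $\gamma_t$ is also non-zero modulo $p$, since $|\gamma_t|<p$. So $f_1$ is square-free and non-constant, and $f_2$ has a simple pole. The claim now follows from \eqref{eq:weil}.
\end{proof}

\section{Averaging over slopes}\label{sec:slopes}

We now take the data of Theorem~\ref{thm:main}. Implied constants may depend on $k$, $B$ and $R$, and we may assume that $N$ is large in terms of these. Put
$$ \mathcal S=\Z^2\cap[-N,N]^2,\qquad P=N^{\frac1{5k}},\qquad E=P^{\frac16}. $$

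\subsection{Slopes and moduli}

For an integer $\theta$ let $\xi_\theta=(1,\theta)$ and $L_\theta(v)=\det(v,\xi_\theta)=\theta v_1-v_2$. The map $\psi_i$ sends the line $v+\Z\xi_\theta$ to a line with direction $A_i\xi_\theta=(\mu_{i,\theta},\nu_{i,\theta})$. The constant $c$ attached to this image in Section~\ref{sec:lines} is
$$ c_{i,\theta}(v)=\det(\psi_i(v),A_i\xi_\theta)=D_iL_\theta(v-z_i),\qquad D_i=\det A_i. $$
It is an integer, it depends on $v$ only through $L_\theta(v)$, and
\begin{equation}\label{eq:difference}
 D_ic_{1,\theta}(v)-D_1c_{i,\theta}(v)=D_1D_iL_\theta(z_i-z_1).
\end{equation}

Let $\Theta$ be the set of integers $\theta\in(E,2E]$ such that $\nu_{i,\theta}\neq0$ for all $i$ and $L_\theta(z_i-z_1)\neq0$ for all $i\geq2$. Each condition excludes at most one $\theta$, because $A_i$ is non-singular and $z_i\neq z_1$. Hence $\#\Theta\geq E/2$. For $\theta\in\Theta$ and $v\in\mathcal S$ we have
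\begin{equation}\label{eq:sizes}
 \nu_{i,\theta}\ll E,\qquad c_{i,\theta}(v)\ll EN.
\end{equation}

\subsection{The primes}

Call a prime $p>P$ \emph{bad} if $h_1\neq0$ and $p\mid h_1$, or if $p$ divides one of the integers \eqref{eq:difference} with $i\geq2$ and $\theta\in\Theta$. These are $O(E)$ non-zero integers of size $N^{O(1)}$, so there are only $O(E)$ bad primes. For $1\leq i\leq k$ let $\mathcal P_i$ be the set of primes in $(2^{i-1}P,2^iP]$ that are not bad. The sets $\mathcal P_i$ are disjoint, and by the prime number theorem
$$ \sigma_i=\sum_{p\in\mathcal P_i}\Big(\frac1p-\frac1{p^2}\Big)\gg\frac1{\log N}. $$
Note also that no prime $p>P$ divides $2D_i\nu_{i,\theta}$ or the difference of two distinct slopes in $\Theta$, since these integers are non-zero and $O(E)$.

\subsection{The weights}

We write $p\parallel c$ if $p\mid c$ and $p^2\nmid c$. Define
$$ w_\theta(v)=\prod_{i=1}^k\frac{\#\{p\in\mathcal P_i:p\parallel c_{i,\theta}(v)\}}{\sigma_i},\qquad w(v)=\frac1{\#\Theta}\sum_{\theta\in\Theta}w_\theta(v). $$
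The function $w_\theta$ is constant on lines of slope $\theta$. A non-zero integer of size $O(EN)$ has $O(1)$ prime factors larger than $P$, and therefore
\begin{equation}\label{eq:wbound}
 0\leq w_\theta(v)\ll(\log N)^k\qquad\text{for }v\in\mathcal S.
\end{equation}

\begin{lem}\label{lem:variance}
We have
$$ \sum_{v\in\mathcal S}(w(v)-1)^2\ll\frac{N^2(\log N)^k}{E}. $$
\end{lem}

\begin{proof}
Let $Q$ be the product of the squares of all primes in $\mathcal P_1\cup\dots\cup\mathcal P_k$, and suppose first that $v$ is uniformly distributed modulo $Q$. For $p\in\mathcal P_i$ the number $c_{i,\theta}(v)$ is then uniformly distributed modulo $p^2$, so each of the $k$ factors of $w_\theta$ has mean $1$. These factors involve disjoint sets of primes and are therefore independent. Thus $w_\theta$ has mean $1$. For $\theta\neq\theta'$ the map $(L_\theta,L_{\theta'})$ has determinant $\pm(\theta-\theta')$, which is prime to $Q$. Hence $w_\theta$ and $w_{\theta'}$ are independent, and $w_\theta w_{\theta'}$ has mean $1$ as well.

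Multiplying out, we can write $w_\theta$ and $w_\theta w_{\theta'}$ as non-negative linear combinations of indicator functions. Each of these is periodic in both coordinates with a period $d\leq(2^kP)^{4k}\ll N^{4/5}$. By comparing $\mathcal S$ from inside and from outside with unions of $d\times d$ squares, we see that the average of such an indicator function over $\mathcal S$ is its mean multiplied by $1+O(N^{-1/5})$. So the averages over $\mathcal S$ of $w_\theta$, and of $w_\theta w_{\theta'}$ for $\theta\neq\theta'$, are $1+O(N^{-1/5})$. By \eqref{eq:wbound} the average of $w_\theta^2$ is $O((\log N)^k)$. The lemma follows by expanding the square, since $E\leq N^{1/5}$.
\end{proof}

\section{Estimating the correlations}\label{sec:estimate}

We keep the notation of Section~\ref{sec:slopes} and put $r=2B+1$ and $J=k+r$. Let $\Omega'$ be the convex subset of $\Omega$ on which the second coordinate of every $\psi_i$ is at least $N/P$.

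\subsection{The sum over a good line}

\begin{prop}\label{prop:good}
Let $\theta\in\Theta$ and $v_0\in\mathcal S$ with $w_\theta(v_0)\neq0$. Then
$$ \sum_{v\in\Omega'\cap(v_0+\Z\xi_\theta)}\mathcal K(v)\,e(\phi(v))\ll\frac NE\,P^{-2^{-J-1}}. $$
\end{prop}

\begin{proof}
The real numbers $x$ with $v_0+x\xi_\theta\in\Omega'$ form an interval $I$, which contains at most $X=3N/E$ integers. Write $\psi_i(v_0+x\xi_\theta)=(m_i(x),n_i(x))$, $\nu_i=\nu_{i,\theta}$ and $c_i=c_{i,\theta}(v_0)$. As $w_\theta(v_0)\neq0$, we have $c_i=p_iq_i$ with $p_i\in\mathcal P_i$ and $p_i\nmid2q_i\nu_i$. By Proposition~\ref{prop:line} our sum equals $\sum_xG_1(x)\cdots G_k(x)F(x)$, where $G_i$ has period $d_i=8|q_i\nu_i|$ and
$$ F(x)=\mathbf 1_I(x)\,e(\Phi(x))\prod_{i=1}^kT_i(n_i(x)),\qquad \Phi(x)=\phi(v_0+x\xi_\theta)+\sum_{i=1}^k\frac{Y_i}{n_i(x)}. $$
Here $T_i=T_{p_i,\lambda_i,\kappa_i}$ with $\lambda_i=-h_i\nu_i\overline{q_i}$. From \eqref{eq:sizes} we get $Y_i\ll EN^{B+1}$ and $d_i\ll E^2N/P$.

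The prime $p_1$ is not bad, and this has two consequences. First, $(\lambda_1,\kappa_1)\neq(0,0)$, because $\tau_1$ is non-trivial. Second, \eqref{eq:difference} shows that $p_1\nmid c_i$ for $i\geq2$. Hence $p_1$ divides none of $d_1,\ldots,d_k$.

We apply Lemma~\ref{lem:vdc} with $G_j=1$ and $d_j=1$ for $k<j\leq J$. We take $H=\lfloor c_0P^{1/2}\rfloor$ with a small constant $0<c_0\leq1$, which is allowed since $P^{1/2}E^2N/P=N/E$. It is then enough to prove
\begin{equation}\label{eq:goal}
 \sum_x\Delta_{y_1}\cdots\Delta_{y_J}F(x)\ll XP^{-\frac12}
\end{equation}
for $y_j=s_jd_j$ with $1\leq s_j<H$. As $H<p_1$, no $y_j$ is divisible by $p_1$.

The summand in \eqref{eq:goal} is $\mathbf 1_{I'}(x)\,e(\Psi(x))\,U(x)$. Here $I'$ is the interval of all $x\in I$ with $x+y_1+\dots+y_J\in I$, the function $\Psi$ is the iterated additive difference of $\Phi$ with steps $y_1,\ldots,y_J$, and
$$ U(x)=\prod_{i=1}^k\big(\Delta_{\nu_iy_1}\cdots\Delta_{\nu_iy_J}T_i\big)(n_i(x)). $$

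We first remove $\Psi$. Since $r>\deg\phi$ and $n_i(x)\geq N/P$ on $I$, we have on this interval
$$ \Phi^{(r)}(x)\ll EN^{B+1}\cdot E^r\Big(\frac PN\Big)^{r+1}. $$
The last $r$ steps $y_j$ are smaller than $H$, and each of the other $k$ differences costs at most a factor $2$. Using $HE\leq P\leq N^{1/5}$ we obtain, for $x\in I'$,
$$ |\Psi(x)|\leq2^kH^r\sup_I|\Phi^{(r)}|\ll N^BP^2\Big(\frac{P^2}N\Big)^r\leq N^{-\frac{B+1}5}\leq N^{-\frac25}. $$
So $e(\Psi(x))$ may be replaced by $1$ at a cost of $O(XN^{-2/5})$.

The $i$-th factor of $U$ has period $p_i$, and the $p_i$ are distinct. Hence $U$ has period $p_1\cdots p_k\ll N^{1/5}$, and its mean is the product of the means of its factors. As $x\mapsto n_1(x)$ is a bijection modulo $p_1$, Lemma~\ref{lem:complete} shows that this mean is $O(P^{-1/2})$. Consequently
$$ \sum_{x\in I'\cap\Z}U(x)\ll XP^{-\frac12}+N^{\frac15}\ll XP^{-\frac12}, $$
which proves \eqref{eq:goal}.
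\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The function $\mathcal K$ vanishes unless the second coordinate of every $\psi_i$ is positive, and this coordinate takes each value at $O(N)$ points of $\mathcal S$. So replacing $\Omega$ by $\Omega'$ changes the sum by $O(N^2/P)$. By Lemma~\ref{lem:variance} and the Cauchy--Schwarz inequality, inserting the weight $w(v)$ changes it by $O(N^2(\log N)^kP^{-1/12})$.

For each $\theta\in\Theta$ the set $\mathcal S$ is covered by $O(EN)$ lines of slope $\theta$. On each of them $w_\theta$ is constant and satisfies \eqref{eq:wbound}. Proposition~\ref{prop:good} therefore gives
$$ \sum_{v\in\Omega'\cap\Z^2}w_\theta(v)\,\mathcal K(v)\,e(\phi(v))\ll N^2(\log N)^kP^{-2^{-J-1}}. $$
We average this over $\theta$. Since $J\geq4$, the two earlier errors are smaller than the right-hand side. Finally $P^{2^{-J-1}}=N^{8\delta/5}$, so the logarithms can be absorbed.
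\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(1) Let $(h_1,\ldots,h_k)\neq0$ with $|h_i|\leq N$. As the centres are pairwise distinct, we may renumber so that $h_1\neq0$. Theorem~\ref{thm:main} with the types $(0,h_i,0)$ gives
$$ \sum_{v\in V_N}e\Big(\sum_{i=1}^kh_i\frac{\overline{m_i}}{n_i}\Big)\ll N^{2-\delta(k,1)}. $$
The first claim follows from \eqref{eq:etk} with $M=N$, for any $\eta<\delta(k,1)$. By \eqref{eq:dedekind}, the types $(h_i,h_i,0)$ give the claim for Dedekind sums. For the sign patterns we expand $\prod_i\frac12\big(1\pm\jac{m_i}{n_i}\big)$ and use the types $(0,0,\kappa_i)$. The condition that $n_i$ is odd is detected by $\frac12(1-e(n_i/2))$, which only introduces linear phases $\phi$.

(2) Denote the sum by $S$. Two applications of the Cauchy--Schwarz inequality give
$$ |S|^4\leq N^4\sum_{|s|,|t|<N}\Big|\sum_{m,n}\mathcal K(m,n)\,\overline{\mathcal K(m+s,n)}\ \overline{\mathcal K(m,n+t)}\,\mathcal K(m+s,n+t)\Big|, $$
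where $(m,n)$ runs over a rectangle in $[1,N]^2$ depending on $s$ and $t$. The complex conjugate of $K_{(g,h,\kappa)}$ is $K_{(-g,-h,\kappa)}$. So the inner sum has the shape of Theorem~\ref{thm:main}, with $4k$ and $3R$ in place of $k$ and $R$. Its centres are $z_i$, $z_i-(s,0)$, $z_i-(0,t)$ and $z_i-(s,t)$. Apart from $O(N)$ pairs $(s,t)$, the point $z_1$ occurs only once in this list. Hence $|S|^4\ll N^7+N^{8-\delta(4k,B)}$.

(3) Let $K=K_{(0,h,0)}$. For $v=(x,y)$ let $M_v$ be the matrix with entries $K(v+(i,j))$, $1\leq i,j\leq H$. We have to bound its operator norm. Fix an integer $l\geq(C+1)/(2\varepsilon)$ and put $\eta=\delta(2l,B)/l$. With $i_{l+1}=i_1$ we have
$$ \|M_v\|^{2l}\leq\Tr(M_vM_v^*)^l=\sum_{i_1,j_1,\ldots,i_l,j_l}\ \prod_{s=1}^lK(v+(i_s,j_s))\,\overline{K(v+(i_{s+1},j_s))}. $$
The terms correspond to closed walks of length $2l$ in the complete bipartite graph on $H+H$ vertices. If a walk uses some edge exactly once, Theorem~\ref{thm:main} bounds the sum of its term over $v\in\{1,\ldots,N\}^2$ by $O(N^{2-l\eta})$. Any other walk has at most $l$ distinct edges, and hence at most $l+1$ distinct vertices. There are $O(H^{l+1})$ such walks. Therefore
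$$ \sum_v\|M_v\|^{2l}\ll N^2H^{l+1}+N^{2-l\eta}H^{2l}\ll N^2H^{l+1}. $$
It follows that $\|M_v\|>H^{1/2+\varepsilon}$ for only $O(N^2H^{1-2l\varepsilon})=O(N^2H^{-C})$ points $v$.
\end{proof}

\section*{Appendix A. Standard formulas}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

The Hilbert symbol $(a,b)_\ell$ on $\Q_\ell^\times$ is symmetric and bimultiplicative, and depends only on the square classes of $a$ and $b$. The square class of an $\ell$-adic unit is determined by its residue modulo $\ell$ if $\ell$ is odd, and modulo $8$ if $\ell=2$. For an odd prime $\ell$ and an $\ell$-adic unit $a$ we have (see \cite[Chapter III]{Se73})
\begin{equation}\label{eq:hilbert1}
 (a,b)_\ell=\jac a\ell^{\ord_\ell b}.
\end{equation}
For $a,b\in\Q^\times$ with $b>0$ the product formula reads
\begin{equation}\label{eq:hilbert2}
 \prod_{\ell\text{ prime}}(a,b)_\ell=1.
\end{equation}

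Let $p$ be an odd prime and $\kappa\in\{0,1\}$. Let $f_1\neq0$ be a polynomial over $\F_p$, and let $f_2$ be a rational function over $\F_p$ which vanishes at infinity and has only simple poles, both of degree at most $d$. Suppose that $f_2\neq0$, or that $\kappa=1$ and $f_1$ is square-free and non-constant. Then Weil's bound (see \cite{We48,CP06}) states that
\begin{equation}\label{eq:weil}
 \sum_{n}\jac{f_1(n)}p^{\kappa}e\Big(\frac{f_2(n)}p\Big)\ll_d\sqrt p,
\end{equation}
where $n$ runs over the elements of $\F_p$ that are neither zeros of $f_1$ nor poles of $f_2$.

For points $x_v\in(\R/\Z)^k$ indexed by a finite set $V$, a box $I\subseteq(\R/\Z)^k$ and an integer $M\geq1$, the Erd\H{o}s--Tur\'an--Koksma inequality (see \cite[Theorem 1.21]{DT97}) is
\begin{equation}\label{eq:etk}
 \#\{v:x_v\in I\}-|I|\cdot\#V\ll_k\frac{\#V}M+\sum_{\substack{\mathbf h\in\Z^k\\0<\|\mathbf h\|_\infty\leq M}}\frac{\big|\sum_{v}e(\mathbf h\cdot x_v)\big|}{\prod_i\max(1,|h_i|)}.
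\end{equation}

For coprime $m,n$ with $n\geq1$ the Dedekind sum satisfies (see \cite{RG72})
\begin{equation}\label{eq:dedekind}
 12\,s(m,n)\equiv\frac{m+\overline m}n\pmod1.
\end{equation}

\end{document}
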